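\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Keplerian shear and Lebesgue spectrum for interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An interval exchange transformation is never mixing, and a typical one has singular spectrum. We study what happens when the lengths of the intervals are random. For every irreducible permutation, the map $(\lambda,x)\mapsto(\lambda,T_\lambda x)$ exhibits keplerian shear. Unless the permutation is a rotation, the correlations of $T_\lambda$ at time $n$ tend to zero in probability, with no exceptional $n$.

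In genus at least two, the speed is polynomial outside a set of parameters of arbitrarily small measure, and the system has countable Lebesgue spectrum orthogonally to the invariant functions. Moreover, given any sequence of distinct integers, almost every orbit of almost every such exchange equidistributes along it. The proofs write a return time as the scalar product of two nearly independent integer vectors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be a transformation preserving a probability measure $\mu$, and let $\mathcal I$ be the $\sigma$-algebra of invariant sets. Following Thomine \cite{Tho}, the system has \emph{keplerian shear} when, for all $f_1,f_2\in L^2(\mu)$,
\[
\EE_\mu(\overline{f_1}\, f_2\circ T^n)\xrightarrow[n\to+\infty]{}\EE_\mu\big(\overline{\EE_\mu(f_1|\mathcal I)}\,\EE_\mu(f_2|\mathcal I)\big).
\]
For an ergodic system this is just mixing. For a family of non-mixing maps $T_\lambda$, gathered into one map $(\lambda,x)\mapsto(\lambda,T_\lambda x)$, it means that averaging over the parameter restores the decay of correlations. The basic examples are families of rotations \cite{Tho,BS1}.

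If $T_\lambda$ is weakly mixing, its correlations tend to zero outside an exceptional set of times of density zero. Boos and Saussol \cite{BS2} observed that shear follows when a given large time is unlikely to be exceptional. They verified this for Chacon maps with random spacers, by means of a local limit theorem. They also pointed out that the known quantitative results, in particular for interval exchanges, bound the size of the exceptional set without locating it.

Interval exchanges are never mixing \cite{Kat}. Almost all of them are rigid, and so have singular spectrum \cite{Vee2}. For permutations other than rotations, almost all of them are weakly mixing. This is due to Avila and Forni \cite{AF}, after \cite{KS,Vee2}, and Avila, Forni and Safaee \cite{AFS} found the speed of the Ces\`aro means. The closest result on the location of exceptional times is due to Chaika \cite{Cha}. He showed that a given $n$ is a rigidity time of a certain special kind with probability $O(1/n)$, and deduced that every set of density one contains a rigidity sequence for almost every exchange. For translation flows, Chaika and Hubert \cite{CH} proved on typical surfaces that averages over the direction converge along times of density one.

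In this article we control all the correlations at each prescribed time. We prove keplerian shear for every irreducible permutation (Theorem \ref{th:shear}). In genus at least two we also determine the spectrum: the singular spectral measures of the fibers average to absolutely continuous measures, and the whole system has countable Lebesgue spectrum (Theorem \ref{th:leb}). One consequence is an analogue for interval exchanges of Weyl's theorem \cite{Weyl} that $(n_k\alpha)$ equidistributes for almost every $\alpha$, whatever the distinct integers $n_k$ (Corollary \ref{cor:main}).

Here is the idea. To study the time $n$, we stop the Rauzy--Veech induction when the towers have height about $\sqrt n$. The $r$-th return time to the base is then
\[
\langle w,h\rangle,
\]
where $h\in\Z^d$ lists the heights and $w\in\Z^d$ counts the passages through each tower. The vector $h$ depends on the past of the induction and $w$ on its future. We show that each of them is spread over its lattice about as much as it can be. For $w$, this prevents the return times from concentrating, and turns weak mixing into mixing in probability. For $w$ and $h$ together, it gives cancellation in the spectral measure through a bilinear inequality.

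Counting Rauzy paths by integer vectors goes back to \cite{Cha}. Cutting a product of matrices in two to obtain a bilinear form on the minor arcs is an idea of Bourgain and Kontorovich \cite{BK}. Exponential sums along towers are the basic tool of \cite{BuSo,AFS}.

The paper is arranged as follows. Section \ref{s:iet} defines the system and states the results. Section \ref{s:ind} sets up the induction and writes correlations in terms of return times. Section \ref{s:dist} bounds the distributions of $w$ and $h$. Section \ref{s:exc} shows that a given time is rarely exceptional, and Section \ref{s:spec} estimates the spectral measures. The main results are deduced in Section \ref{s:end}.

\section{Interval exchange transformations}\label{s:iet}

Let $\A$ be an alphabet with $d\ge2$ letters. A permutation is a pair $\pi=(\pi_0,\pi_1)$ of bijections $\A\to\{1,\dots,d\}$, viewed as a top row and a bottom row. We always assume it \emph{irreducible}: for $1\le k<d$, the first $k$ letters of the two rows form different sets. It is a \emph{rotation} if $\pi_1-\pi_0$ is constant modulo $d$. Let
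\[
\Delta=\Big\{\lambda\in\R_{>0}^\A:\sum_\alpha\lambda_\alpha=1\Big\},
\]
with its normalized Lebesgue measure $\PP$ and expectation $\EE$.

\begin{definition}[Interval exchange]
For $\lambda\in\Delta$, cut $[0,1)$ into half-open intervals $I_\alpha$ of lengths $\lambda_\alpha$, in the order of the top row. The map $T_\lambda=T_{\pi,\lambda}$ translates $I_\alpha$ by $(\Omega_\pi\lambda)_\alpha$, where
\[
(\Omega_\pi)_{\alpha\beta}=\one_{\{\pi_1(\beta)<\pi_1(\alpha)\}}-\one_{\{\pi_0(\beta)<\pi_0(\alpha)\}}.
\]
The rank of $\Omega_\pi$ is an even number $2g$, and $g$ is the genus of $\pi$.
\end{definition}

For instance, reversing the order of $d$ intervals gives $g=\lfloor d/2\rfloor$. Our dynamical system is
\[
X=\Delta\times[0,1),\qquad \mu=\PP\otimes\mathrm{Leb},\qquad T(\lambda,x)=(\lambda,T_\lambda x).
\]
Almost every $T_\lambda$ is ergodic \cite{Vee1}, so the invariant functions are the functions of $\lambda$. We write $|J|$ for the Lebesgue measure of a set.

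\begin{definition}[Size of the correlations]
We set
\[
D_n(\lambda)=\sup_{J,J'}\big|\,|J\cap T_\lambda^{-n}J'|-|J|\,|J'|\,\big|,\qquad W_L(\lambda)=\frac1L\sum_{k=0}^{L-1}D_k(\lambda),
\]
where $J$ and $J'$ range over the subintervals of $[0,1)$.
\end{definition}

\begin{theorem}[Keplerian shear]\label{th:shear}
Let $\pi$ be irreducible.
\begin{enumerate}
\item The system $(X,\mu,T)$ exhibits keplerian shear.
\item If $\pi$ is not a rotation, then $\EE(D_n)\to0$ as $n\to\infty$.
\item If $g\ge2$, there is $c>0$ with the following property. For every $\varepsilon>0$ there is a set $\Lambda_\varepsilon\subset\Delta$ with $\PP(\Lambda_\varepsilon)>1-\varepsilon$ and $\EE(\one_{\Lambda_\varepsilon}D_n)=O(n^{-c})$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lebesgue spectrum]\label{th:leb}
Let $g\ge2$. On the orthogonal complement of the invariant functions, the operator $f\mapsto f\circ T$ has Lebesgue spectrum with countably infinite multiplicity.
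\end{theorem}

\begin{corollary}[Prescribed times and frequencies]\label{cor:main}
Let $g\ge2$. There is $c>0$ such that the following holds.
\begin{enumerate}
\item Let $(n_k)$ be any sequence of distinct positive integers. For almost every $(\lambda,x)$, the sequence $(T_\lambda^{n_k}x)$ equidistributes in $[0,1)$, and its first $N$ terms have discrepancy $O(N^{-c})$.
\item If moreover $\sum_k n_k^{-c}<\infty$, then almost every $T_\lambda$ is mixing along $(n_k)$.
\item Let $Z\subset\TT=\R/\Z$ be a Borel set with $|Z|=0$. For almost every $\lambda$, no spectral measure of $T_\lambda$ on the functions of zero mean charges $Z$.
\end{enumerate}
\end{corollary}

We do not know whether Theorem \ref{th:leb} holds for the permutations of genus one that are not rotations.

Below, $C$ denotes constants which may change from line to line and depend only on $\pi$. We write $|v|$ for the largest modulus of a coordinate of a vector $v$. We write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $e(\theta)=\exp(2i\pi\theta)$.

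\section{Returns and induction}\label{s:ind}

We recall the Rauzy--Veech induction; the facts listed here can be found in \cite{Vee1,Via}. Let $a$ and $b$ be the last letters of the top and bottom rows. They differ by irreducibility. If $\lambda_a>\lambda_b$, a \emph{top step} replaces the exchange by its first return map to the interval shortened on the right by $\lambda_b$. The top row is kept, and $b$ is moved in the bottom row to the place just after $a$. The return times $h_\alpha$, which are initially all equal to $1$, change by $h_b\mapsto h_b+h_a$. If $\lambda_b>\lambda_a$, a \emph{bottom step} does the same with the two rows, and the letters $a$ and $b$, exchanged.

The steps are the arrows of a finite strongly connected graph. Each vertex receives one arrow of each type, and all vertices have the same genus. For almost every $\lambda$ the induction continues forever, the return times tend to infinity, and $T_\lambda$ has no periodic point.

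A path $\gamma$ in this graph has a nonnegative matrix $B_\gamma\in\mathrm{SL}(d,\Z)$. The parameters whose induction starts with $\gamma$ form the \emph{cylinder} $\Delta_\gamma=\Delta\cap B_\gamma^*\R_{>0}^\A$. For such a parameter, the induced map exchanges intervals $I^\gamma_\alpha$. Their union $I^\gamma$ is an interval starting at $0$, and their return times are the coordinates of $h=h^\gamma=B_\gamma(1,\dots,1)$.

The intervals $T_\lambda^iI^\gamma_\alpha$, $0\le i<h_\alpha$, are the \emph{levels} $(\alpha,i)$ of the \emph{tower} $\alpha$. They partition $[0,1)$, and their left-to-right order is the same for all $\lambda\in\Delta_\gamma$. The entry $(B_\gamma)_{\alpha\beta}$ counts the levels of the tower $\alpha$ that lie in $I_\beta$. We parametrize $\Delta_\gamma$ by the normalized lengths $y\in\Delta$ of the induced map. Then
\begin{equation}\label{eq:jac}
|I^\gamma_\alpha|=\frac{y_\alpha}{\langle h,y\rangle},\qquad d\PP(\lambda)=\frac{d\PP(y)}{\langle h,y\rangle^d},\qquad \PP(\Delta_\gamma)=\prod_\alpha h_\alpha^{-1}.
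\end{equation}

Fix a path $\gamma_*$ whose matrix has positive entries. Let $C_0$ be the largest entry, $\pi_*$ the end of $\gamma_*$, and $\Omega=\Omega_{\pi_*}$.

\begin{definition}[Towers of scale $S$]
Let $S\ge1$. Run the induction until $|h|\ge S$, then continue until a complete copy of $\gamma_*$ has been followed. We denote the resulting path by $\gamma(\lambda,S)$, and the set of these paths by $\Gamma(S)$.
\end{definition}

We use this definition with starting vertex $\pi$ or $\pi_*$. No element of $\Gamma(S)$ begins another one, so the open cones $B_\gamma^*\R^\A_{>0}$, $\gamma\in\Gamma(S)$, are disjoint. If $S'\ge S$, then $\gamma(\lambda,S')$ extends $\gamma(\lambda,S)$. Each $\gamma\in\Gamma(S)$ ends with $\gamma_*$, whence
\begin{equation}\label{eq:bal}
\min_\alpha h_\alpha\ge\max(S,|h|/C_0).
\end{equation}
By \eqref{eq:jac}, its levels have length at most $1/S$ and $\PP(\Delta_\gamma)\le S^{-d}$. Moreover, conditionally on $\Delta_\gamma$, the density of $y$ is at most $C_0^d$.

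\begin{lemma}[Overshoot]\label{l:over}
There is $c_0\in(0,1]$ such that, for all $K,S\ge1$,
\[
\PP\big(|h^{\gamma(\lambda,S)}|>KS\big)\le CK^{-c_0}.
\]
\end{lemma}

\begin{proof}
We use the following result of Kerckhoff \cite[Corollary 1.7]{Ker}; see also \cite[Section 5]{AGY}. There are $C,p>0$ such that, conditionally on any cylinder, with probability at least $p$ the induction reaches heights whose mutual ratios are at most $C$ before $|h|$ is multiplied by $C$.

From there, by \eqref{eq:jac}, the conditional probability of taking a shortest path to the start of $\gamma_*$ and then following $\gamma_*$ is bounded below. So, conditionally on any cylinder, with probability at least some $p'>0$ a copy of $\gamma_*$ is followed before $|h|$ is multiplied by some constant $C'$. One step at most doubles $|h|$. Repeating this trial $j$ times, we see that $|h^{\gamma(\lambda,S)}|>2(2C')^jS$ has probability at most $(1-p')^j$.
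\end{proof}

Let $R_y=T_{\pi_*,y}$. For $x\in[0,1)$, let $\alpha_r=\alpha_r(y,x)$ be the letter of the interval containing $R_y^rx$. Let $w_r=w_r(y,x)\in\Z^\A$ count the occurrences of each letter among $\alpha_0,\dots,\alpha_{r-1}$. These objects do not depend on the path $\gamma\in\Gamma(S)$ that led to $y$. The $r$-th return time of $T_\lambda$ to $I^\gamma$, for the point with rescaled position $x$, is $\langle w_r,h\rangle$.

If $f$ is a real function on the set of levels, we extend it by $f(\alpha,i)=0$ for $i\notin[0,h_\alpha)$ and put
\[
F_\alpha(\theta)=\sum_if(\alpha,i)e(i\theta).
\]
Such an $f$ defines a step function on $[0,1)$ for every $\lambda\in\Delta_\gamma$.

\begin{proposition}[Formula for correlations]\label{p:cor}
Let $n=NS$ and $1\le K\le N/4$. Let $\gamma\in\Gamma(S)$ satisfy $|h|\le KS$, and let $f_1,f_2$ be real functions on its levels. For $\lambda\in\Delta_\gamma$ and every integer $m\in[n/2,2n]$,
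\[
\int_0^1f_1\cdot f_2\circ T_\lambda^m=\frac1{\langle h,y\rangle}\sum_{N/(4K)\le r\le3N}\ \int_0^1c_{\alpha_0\alpha_r}\big(m-\langle w_r,h\rangle\big)\,dx,
\]
where $c_{\alpha\beta}(k)=\sum_if_1(\alpha,i)f_2(\beta,i+k)$. Moreover $\sum_kc_{\alpha\beta}(k)e(k\theta)=\overline{F_{1,\alpha}(\theta)}F_{2,\beta}(\theta)$.
\end{proposition}

\begin{proof}
After $m$ steps, the point at level $i$ above $x$ is at level $j=i+m-\langle w_r,h\rangle$ above $R_y^rx$, for the unique $r\ge0$ such that $0\le j<h_{\alpha_r}$. This gives the formula with a sum over all $r\ge0$. A nonzero term requires $|m-\langle w_r,h\rangle|<KS\le n/4$. Since $rS\le\langle w_r,h\rangle\le rKS$, it has $N/(4K)\le r\le3N$. The last identity follows by expanding the product.
\end{proof}

\section{Distribution of $r$-th returns and of heights}\label{s:dist}

\subsection{The number of passages}

For fixed $r$, the vector $w_r$ has $O(r^{d-1})$ possible values. We show that none of them is much more likely than $r^{1-d}$.

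\begin{proposition}[Distribution of $w_r$]\label{p:w}
Let $K\ge2$ and $N\ge16K^3$. There is a set $Y\subset\Delta$, with $\PP(\Delta\setminus Y)\le CK^{-c_0}$ and $\min_\alpha y_\alpha\ge1/K$ on $Y$, which has the following property. If $w\in\Z_{\ge0}^\A$ and $r=\sum_\alpha w_\alpha$ lies in $[N/(4K),3N]$, then
\[
V(w):=\mu\{(y,x):y\in Y,\ w_r(y,x)=w\}\le CK^{3d+6}N^{1-d}.
\]
\end{proposition}

For all other $w$ we put $V(w)=0$.

\begin{proof}
Let $M=N/(16K^3)$. Consider the paths $\gamma_1=\gamma(y,M)$ and $\gamma_2=\gamma(y,2KM)$, starting at $\pi_*$. Let $Y$ be the set of $y$ for which $R_y$ has no periodic point and
\[
\min_\alpha y_\alpha\ge1/K,\qquad |h^{\gamma_1}|\le KM,\qquad |h^{\gamma_2}|\le2K^2M.
\]
The bound on $\PP(\Delta\setminus Y)$ follows from Lemma \ref{l:over}.

Let $y\in Y$ and $w_r(y,x)=w$, and put $x_j=R_y^jx$. The points $x_0,\dots,x_r$ are distinct, and we rank them from left to right. We attach three integers to $(y,x)$: the rank of $x_0$, the rank of $x_r$, and the number $p$ of these points that lie in $I^{\gamma_1}$. By \eqref{eq:bal}, $p\le1+r/M\le CK^3$. So there are at most $CK^3N^2$ triples. We claim that $w$ and the triple determine $\gamma_1$, and leave at most $d$ choices for the level of $\gamma_1$ containing $x$.

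Remove $x_r$. The remaining points, from left to right, fall into consecutive blocks of sizes $w_\alpha$, in the order of the top row. The block $\alpha$ consists of the points of $I_\alpha$. If we remove $x_0$ instead, we get blocks of the same sizes in the order of the bottom row. The map $R_y$ sends each block of the first kind increasingly onto the corresponding block of the second kind. Starting from the rank of $x_0$, we thus recover the rank of every $x_j$, and the letters $\alpha_0,\dots,\alpha_{r-1}$. The points in $I^{\gamma_1}$ are the $p$ leftmost ones. So we also recover the first and last times $r_1,r_2$ of a visit to $I^{\gamma_1}$, and the vector $w_{r_2}-w_{r_1}$.

Since $r\ge2|h^{\gamma_2}|$, the orbit segment runs through a whole tower of $\gamma_2$ and returns to its base. The path $\gamma_2$ consists of $\gamma_1$ followed by a path ending with $\gamma_*$, so this tower runs through every tower of $\gamma_1$. Therefore $w_{r_2}-w_{r_1}=B_{\gamma_1}^*w'$, where $w'$ has positive coordinates. The open cones of the elements of $\Gamma(M)$ are disjoint, so this vector determines $\gamma_1$. Finally, $x$ lies in a level $(\alpha,0)$ if $r_1=0$, and in a level $(\alpha,h^{\gamma_1}_\alpha-r_1)$ otherwise. This proves the claim.

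Once $\gamma_1$ and the level are fixed, $(y,x)$ lies in a set of measure at most $M^{-d}\cdot M^{-1}$. Hence $V(w)\le CK^3N^2M^{-d-1}$, which is the stated bound.
\end{proof}

\subsection{The heights}

The next result is a discrete form of Veech's zippered rectangles \cite{Vee1}. In that construction the heights must lie in the image of $\Omega$. Ours need not, and we have to follow a bounded error along the induction.

\begin{proposition}[Coding of paths]\label{p:h}
To each nonempty path $\gamma$ from $\pi$ to $\pi_*$ one can attach $\tau^\gamma\in\Z^\A$ such that
\[
|\tau^\gamma|\le2|h^\gamma|,\qquad h^\gamma+\Omega\tau^\gamma\in\{0,1\}^\A,
\]
and such that $\gamma\mapsto(h^\gamma,\tau^\gamma)$ is injective.
\end{proposition}

\begin{proof}
We update positive numbers $u_\alpha,v_\alpha$ with $u_\alpha+v_\alpha=h_\alpha$, and a number $z$, along the path. Initially $u_\alpha=v_\alpha=1/2$ and $z=0$. Recall that $a,b$ are the current last letters of the top and bottom rows.
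\begin{itemize}
\item In a top step, we set $z=-v_b$ and then replace $v_b$ by $v_b+h_a$.
\item In a bottom step, we set $z=u_a$ and then replace $u_a$ by $u_a+h_b$.
\end{itemize}
Let $u_\alpha^+$ be the value of $u$ at the letter following $\alpha$ in the top row, with $u_a^+=z$. Let $v_\alpha^+$ be the value of $v$ at the letter following $\alpha$ in the bottom row, with $v_b^+=-z$. Put
\[
s_\alpha=h_\alpha-u_\alpha^+-v_\alpha^+.
\]
Initially $s_a=s_b=1/2$ and the other $s_\alpha$ vanish.

In terms of the old values, a top step has the effect
\[
u_a^+\mapsto-v_b,\qquad v_a^+\mapsto v_b+h_a,\qquad v_b^+\mapsto v_a^+,
\]
and leaves the other $u^+_\alpha,v^+_\alpha$ unchanged. Indeed, if $b$ follows $a$ in the bottom row, then $b$ remains last and the new $v_b^+$ is $v_b=v_a^+$. Otherwise the letter preceding $b$ becomes last, and its $v^+$ is still $v_b$. Since the old values satisfy $u_a^++v_b^+=0$, the step replaces $(s_a,s_b)$ by $(0,s_a+s_b)$ and keeps the other $s_\alpha$. A bottom step is symmetric. Hence we always have
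\[
s_\alpha\ge0,\qquad\sum_\alpha s_\alpha=1.
\]

We now show that the last vertex and the final vectors $u,v$ determine the path. The path is empty exactly when $h=(1,\dots,1)$. Otherwise, consider the number $h_a-v_a^+=z+s_a$. It can be read from these data because $a\ne b$. After a top step it is negative, since $s_a=0$ and $z<0$. After a bottom step it is positive, since $z>0$. So we know the type of the last step. This gives the previous vertex and the previous $u,v$, and we continue backwards.

For a nonempty path, $z$ and all the $u_\alpha$ belong to $\frac12+\Z$ and have modulus at most $|h|$. Thus $\tau_\alpha=u_\alpha^+-u_\alpha$ is an integer of modulus at most $2|h|$. We also have $v_\alpha^+-v_\alpha=-\tau_\alpha-s_\alpha$. The first letter of the top row never changes and keeps $u=1/2$. Likewise the first letter of the bottom row keeps $v=1/2$. Summing along the rows of $\pi_*=(\pi_{*0},\pi_{*1})$ gives
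\[
u_\alpha=\frac12+\sum_{\pi_{*0}(\beta)<\pi_{*0}(\alpha)}\tau_\beta,\qquad v_\alpha=\frac12-\sum_{\pi_{*1}(\beta)<\pi_{*1}(\alpha)}(\tau_\beta+s_\beta).
\]
The first equality shows that $(h,\tau)$ determines $u,v$, and hence $\gamma$. Adding the two equalities shows that the integer $h_\alpha+(\Omega\tau)_\alpha$ lies in $[0,1]$.
\end{proof}

\section{Exceptional sets}\label{s:exc}

This section shows that a bound on Ces\`aro means passes, with high probability, to each single time. It applies to every irreducible permutation.

\begin{proposition}[A given time is rarely exceptional]\label{p:transfer}
There is $c_1>0$ such that, for all $n\ge1$ and $\eta>0$, with $L=\lceil n^{1/4}\rceil$,
\[
\EE\big(D_n\one_{\{W_L\le\eta\}}\big)\le C\eta^{c_1}.
\]
\end{proposition}

Since $D_n\le1$, we may assume that $\eta$ is small. Since $D_0\ge1/4$, we may also assume that $\eta\ge1/(4L)$, as the event is otherwise empty. Throughout the section we set
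\[
K=\lfloor\eta^{-1/(6d+24)}\rfloor,\qquad S=\sqrt n/K,\qquad N=K\sqrt n.
\]
For small $\eta$ we have $2\le K\le S$ and $N\ge16K^3$. We take $Y$ and $V$ from Proposition \ref{p:w}, and fix $\gamma\in\Gamma(S)$ with $|h|\le KS$.

\begin{lemma}[Return times do not concentrate]\label{l:conc}
For every integer $m$,
\[
\sum_{w:\langle w,h\rangle=m}V(w)\le CK^{3d+6}S^{-1}.
\]
\end{lemma}

\begin{proof}
The coordinates of $h$ have greatest common divisor $1$, because $B_\gamma\in\mathrm{SL}(d,\Z)$. Fix a letter $\alpha$. In the equation $\langle w,h\rangle=m$, the coordinates $w_\beta$, $\beta\neq\alpha$, determine $w_\alpha$ and satisfy
\[
\sum_{\beta\ne\alpha}w_\beta h_\beta\equiv m\pmod{h_\alpha}.
\]
The left side maps $(\Z/h_\alpha\Z)^{d-1}$ onto $\Z/h_\alpha\Z$, so there are $h_\alpha^{d-2}$ solutions modulo $h_\alpha$. As $S\le h_\alpha\le N$, the equation has at most $(4N/h_\alpha)^{d-1}h_\alpha^{d-2}\le CN^{d-1}/S$ solutions in $[0,3N]^\A$. We conclude with Proposition \ref{p:w}.
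\end{proof}

\begin{lemma}\label{l:single}
Let $f_1,f_2$ be real functions on the levels of $\gamma$, with $|f_1|\le1$. Then
\[
\int_Y\Big|\int_0^1f_1\cdot f_2\circ T_\lambda^n\Big|\,d\PP(y)\le CK^{3d+7}S^{-1}\max_\beta\|F_{2,\beta}\|_\infty.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{p:cor} and Lemma \ref{l:conc}, the left side is at most
\[
\frac1S\sum_{\alpha,\beta}\sum_wV(w)\,\big|c_{\alpha\beta}(n-\langle w,h\rangle)\big|\le\frac{CK^{3d+6}}{S^2}\sum_{\alpha,\beta}\sum_k|c_{\alpha\beta}(k)|.
\]
There are at most $2KS$ nonzero terms in the sum over $k$. By the Cauchy--Schwarz inequality and Parseval's identity, this sum is at most
\[
(2KS)^{1/2}\|F_{1,\alpha}F_{2,\beta}\|_{L^2}\le2KS\,\|F_{2,\beta}\|_\infty.\qedhere
\]
\end{proof}

The sums $F_{2,\beta}$ do not depend on $y$. So one good parameter in the cylinder is enough to control them.

\begin{lemma}\label{l:tower}
Suppose that $\lambda^*\in\Delta_\gamma$ has coordinate $y^*\in Y$ and satisfies $W_L(\lambda^*)\le\eta$. Let $J$ be an interval which is a union of levels for $\lambda^*$, and let $f=\one_J-|J|$. Then $\|F_\beta\|_\infty\le CK^2S\sqrt\eta$ for every $\beta$.
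\end{lemma}

\begin{proof}
Fix $\theta$ and let $A=\frac1L\sum_{l<L}e(l\theta)f\circ T_{\lambda^*}^l$. Expanding the square gives $\int_0^1|A|^2\le2W_L(\lambda^*)\le2\eta$. For $0\le i\le h_\beta-L$, the function $A$ takes a constant value $A_i$ on the level $(\beta,i)$, and
\[
\Big|F_\beta(\theta)-\sum_{0\le i\le h_\beta-L}e(i\theta)A_i\Big|\le2L.
\]
Each of these levels has length at least $1/(K^2S)$, by \eqref{eq:jac}. So $\sum_i|A_i|^2\le2\eta K^2S$, and $|F_\beta(\theta)|\le(2\eta K^3S^2)^{1/2}+2L$. Finally $L/S=KL/\sqrt n\le4K/L\le16K\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:transfer}]
Suppose that $\Delta_\gamma$ contains a parameter $\lambda^*$ as in Lemma \ref{l:tower}. Choose sets $\emptyset=J_0\subset J_1\subset\dots\subset J_K=[0,1)$, each made of the leftmost levels, whose lengths $p_j$ for $\lambda^*$ satisfy $|p_j-j/K|\le1/S$. The order of the levels is constant on $\Delta_\gamma$. Hence $J_j$ defines, for each $\lambda\in\Delta_\gamma$, an interval $J_j(\lambda)$ starting at $0$. Put
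\[
E(\lambda)=\max_{i,j}\big|\,|J_i(\lambda)\cap T_\lambda^{-n}J_j(\lambda)|-p_j|J_i(\lambda)|\,\big|.
\]
Lemmas \ref{l:single} and \ref{l:tower}, applied to each pair $(i,j)$, give
\[
\int_YE\,d\PP(y)\le CK^{3d+11}\sqrt\eta\le C/K.
\]

Taking $i=K$ shows that $|J_j(\lambda)|$ differs from $p_j$ by at most $E$. Thus consecutive endpoints of the $J_j(\lambda)$ are at distance at most $3/K+2E$. Approximating arbitrary intervals by differences of the $J_j(\lambda)$, we get $D_n\le C(E+1/K)$. Therefore $\int_YD_n\,d\PP(y)\le C/K$.

If $\Delta_\gamma$ contains no such $\lambda^*$, then $W_L>\eta$ for all $y\in Y$. Now sum over $\gamma$, recalling that the conditional density of $y$ is bounded. The parameters with $|h|>KS$ or $y\notin Y$ have measure at most $CK^{-c_0}$. The expectation is therefore at most $CK^{-c_0}$, as required.
\end{proof}

\section{Estimates for the averaged spectral measures}\label{s:spec}

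In this section $g\ge2$. We use neither weak mixing nor Section \ref{s:exc}.

\subsection{A bilinear inequality}

For $n\geq1$, we measure how far $\theta\in\TT$ is from the rationals at scale $1/n$ by
\[
H_n(\theta)=\min_{q\ge1}\max(q,n\|q\theta\|).
\]
This is nondecreasing in $n$, and the triangle inequality gives
\begin{equation}\label{eq:H}
H_n(\theta+\theta')\ge\frac{H_n(\theta)}{1+n\|\theta'\|}.
\end{equation}
The following estimate is of a classical type.

\begin{lemma}\label{l:bil}
Let $P_1\ge P_2\ge2$. Let $\xi$ and $\zeta$ be complex sequences on $\Z^\A$, supported in $[-P_1,P_1]^\A$ and $[0,P_2]^\A$ respectively. With $H=H_{P_1P_2}(\theta)$,
\[
\Big|\sum_{\tau,w}\xi_\tau\zeta_w\,e(\theta\langle w,\Omega\tau\rangle)\Big|\le C(P_1P_2)^{d/2}(\log P_2)^g\Big(\frac1H+\frac1{P_2}\Big)^g\|\xi\|_2\|\zeta\|_2.
\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality in $w$, expand the square and sum the geometric series. Using $2|\xi_\tau\xi_{\tau'}|\le|\xi_\tau|^2+|\xi_{\tau'}|^2$, we bound the square of the left side by
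\[
C\|\xi\|_2^2\|\zeta\|_2^2\sum_{|\tau|\le2P_1}\prod_\alpha\min\big(P_2,\|\theta(\Omega\tau)_\alpha\|^{-1}\big).
\]
Choose $2g$ independent rows of $\Omega$. Prescribing the corresponding coordinates of $\Omega\tau$ leaves at most $CP_1^{d-2g}$ choices of $\tau$. Bounding the other factors by $P_2$, we see that the last sum is at most
\[
C(P_1P_2)^{d-2g}\,\Sigma^{2g},\qquad\Sigma=\sum_{|k|\le2dP_1}\min\big(P_2,\|k\theta\|^{-1}\big).
\]

Let $\nu$ be the number of integers $|k|\le4dP_1$ with $\|k\theta\|\le1/P_2$. By taking differences, an arc of length $1/P_2$ contains $k\theta$ for at most $\nu$ values of $k$ with $|k|\le2dP_1$. So $\Sigma\le C\nu P_2\log P_2$.

To bound $\nu$, consider the planar lattice $\{(k/P_1,P_2(k\theta-l)):k,l\in\Z\}$. It has covolume $P_2/P_1$, and its nonzero vectors have length at least $\min(H/P_1,P_2)$. By Minkowski's second theorem, it has at most $C(1+P_1/H+P_1/P_2)$ points in the box $[-4d,4d]^2$. Hence $\nu\le CP_1(1/H+1/P_2)$, and the lemma follows.
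\end{proof}

\subsection{Minor arcs}

\begin{definition}[Base functions]
Let $S\ge1$. A base function of scale $S$ is a function $f$ on $X$ of the following form. For each $\gamma\in\Gamma(S)$ there is a set of letters $\A_\gamma$, possibly empty, such that
\[
f(\lambda,\cdot)=\sqrt S\sum_{\alpha\in\A_\gamma}\one_{I^\gamma_\alpha}\qquad\text{for }\lambda\in\Delta_\gamma.
\]
\end{definition}

By \eqref{eq:bal}, we have $\int_0^1f(\lambda,x)^2dx\le1$, and two visits of an orbit to the support of $f$ are at least $S$ steps apart. Let $\sigma$ be the spectral measure of $f$ for $T$. It is a symmetric measure on $\TT$ of mass at most $1$, with $\hat\sigma(m)=\int f\cdot f\circ T^md\mu$. It is the average over $\lambda$ of the spectral measures of $f(\lambda,\cdot)$ for $T_\lambda$.

Fix a smooth even function $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$, and put
\[
\rho_n(\theta)=\sum_{m\in\Z}\phi(m/n)\hat\sigma(m)e(m\theta),\qquad k_n(\theta)=\sum_{m>0}\big(\phi(m/n)-\phi(2m/n)\big)e(m\theta).
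\]
The frequencies of $k_n$ lie in $[n/2,2n]$, and $\rho_n-\rho_{n/2}=2\operatorname{Re}(k_n*\sigma)$. By Poisson summation, for every $j$,
\begin{equation}\label{eq:ker}
|k_n(\theta)|\le C_j\,n(1+n\|\theta\|)^{-j}.
\end{equation}
The kernel $\Phi_n(\theta)=\sum_m\phi(m/n)e(m\theta)$ obeys the same bound. We define the minor arcs by
\[
\mathfrak m_n=\{\theta\in\TT:H_n(\theta)\ge n^{2/5}\}.
\]

\begin{proposition}[Minor arcs]\label{p:minor}
There is $\delta>0$ such that, for every base function of scale $S$ and every $n\ge S$,
\[
\int_{\mathfrak m_n}|\rho_n-\rho_{n/2}|\,d\theta\le C(n/S)^{-\delta}.
\]
\end{proposition}

\begin{proof}
Let $S_1=\max(S,\sqrt n)$ and $N=n/S_1$. Then
\begin{equation}\label{eq:scales}
(n/S)^{1/2}\le N\le\sqrt n\le S_1,\qquad S_1/S\le N.
\end{equation}
The integral is bounded, by \eqref{eq:ker}, so we may assume that $N$ is large. Put $K=N^\kappa$, where $\kappa>0$ is a small constant chosen at the end, and take $Y$ and $V$ from Proposition \ref{p:w}.

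\emph{Reduction to a bilinear sum.} Let $\Gamma'$ be the set of $\gamma\in\Gamma(S_1)$ with $|h^\gamma|\le KS_1$. Let $\sigma'$ be the part of $\sigma$ which comes from the parameters with $\gamma(\lambda,S_1)\in\Gamma'$ and $y\in Y$. The positive measure $\sigma-\sigma'$ has mass at most $CK^{-c_0}$. Hence
\begin{equation}\label{eq:bad}
\|k_n*(\sigma-\sigma')\|_{L^1}\le CK^{-c_0}.
\end{equation}

Each $\gamma\in\Gamma'$ extends an element of $\Gamma(S)$. So $f$ is constant on the levels of $\gamma$, with values that do not depend on $y$. Let $F_{\gamma,\alpha}$ be the associated exponential sums. By Proposition \ref{p:cor} and \eqref{eq:jac}, the Fourier coefficients of $\sigma'$ in $[n/2,2n]$ are those of
\[
G(\theta)=\sum_{\gamma\in\Gamma'}\ \sum_{N/(4K)\le r\le3N}\int_Y\int_0^1\overline{F_{\gamma,\alpha_0}(\theta)}F_{\gamma,\alpha_r}(\theta)\,e\big(\theta\langle w_r,h^\gamma\rangle\big)\frac{dx\,d\PP(y)}{\langle h^\gamma,y\rangle^{d+1}}.
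\]
Thus $k_n*\sigma'=k_n*G$.

We separate the variables in the denominator. The function $(p,y)\mapsto\langle p,y\rangle^{-d-1}$ is smooth near the compact set $[1/C_0,1]^\A\times\overline\Delta$. On this set it agrees with a smooth compactly supported function on $\R^\A\times\R^\A$. By Fourier inversion, it is an integral of products $e(\langle p,p'\rangle)e(\langle y,y'\rangle)$ against a fixed finite measure in $(p',y')$. We use this with $p=h^\gamma/|h^\gamma|$.

We also split $G$ according to the letters $\alpha_0,\alpha_r$ and the vector $h^\gamma+\Omega\tau^\gamma\in\{0,1\}^\A$ of Proposition \ref{p:h}. In each of these finitely many parts, $\tau^\gamma$ determines $\gamma$. It follows that $G(\theta)$ is a superposition, with bounded total weight, of sums
\[
S_1^{-d-1}\sum_{\tau,w}\xi_\tau\zeta_w\,e(-\theta\langle w,\Omega\tau\rangle).
\]
Here $|\zeta_w|\le V(w)$, the sequence $\xi$ is supported in $|\tau|\le2KS_1$, and
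\[
\|\xi\|_2\le A(\theta):=\Big(\sum_{\gamma\in\Gamma'}\sum_\alpha|F_{\gamma,\alpha}(\theta)|^4\Big)^{1/2}.
\]

\emph{Estimate of the sum.} Proposition \ref{p:w} gives $\|\zeta\|_2\le K^CN^{1-d/2}$. We apply Lemma \ref{l:bil} with $P_1=2KS_1$ and $P_2=3N$, and obtain
\begin{equation}\label{eq:G}
|G(\theta)|\le K^C(\log N)^g\,N\,S_1^{-d/2-1}A(\theta)\Big(\frac1{H_n(\theta)}+\frac1N\Big)^g.
\end{equation}

By \eqref{eq:jac}, $\Gamma'$ has at most $(KS_1)^d$ elements. Each $F_{\gamma,\alpha}$ is $\sqrt S$ times a sum of at most $2KS_1/S$ distinct characters. Hence $\int|F_{\gamma,\alpha}|^4\le S^2(2KS_1/S)^3$, and
\[
\|A\|_{L^1}\le\|A\|_{L^2}\le K^CS_1^{(d+3)/2}S^{-1/2}.
\]

For $\theta\in\mathfrak m_n$ we have $H_n(\theta)\ge N^{4/5}$. So, by \eqref{eq:H},
\[
\frac1{H_n(\theta-\theta')}+\frac1N\le2N^{-4/5}(1+n\|\theta'\|).
\]
The integral of $|k_n(\theta')|(1+n\|\theta'\|)^g$ is bounded, by \eqref{eq:ker}. We deduce from \eqref{eq:G} and \eqref{eq:scales} that
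\[
\int_{\mathfrak m_n}|k_n*G|\le K^C(\log N)^g\,(S_1/S)^{1/2}N^{1-4g/5}\le K^C(\log N)^gN^{3/2-4g/5}.
\]
Since $g\ge2$, the last exponent is at most $-1/10$. For small $\kappa$, this bound and \eqref{eq:bad} are both $O(N^{-2\delta})$ for some $\delta>0$. We conclude by \eqref{eq:scales}.
\end{proof}

\subsection{Major arcs}

Proposition \ref{p:minor} says nothing near the rationals. However, a number which is close to a rational at one scale lies on the minor arcs at somewhat coarser scales. This is enough to show that $\sigma$ does not charge the well approximable irrationals.

From now on $n$ and $n_1$ are powers of $2$. We write $Z^s$ for the closed $s$-neighbourhood of $Z\subset\TT$.

\begin{lemma}\label{l:test}
Let $Z$ be compact, $0<s<1/2$ and $n_1\ge S$. Suppose that $Z^s\subset\mathfrak m_n$ whenever $n_1<n\le s^{-41/40}$. Then there is a smooth function $\psi$ with $\one_Z\le\psi\le\one_{Z^s}$ and
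\[
\Big|\int\psi\,d\sigma-\int\psi\rho_{n_1}\,d\theta\Big|\le C(n_1/S)^{-\delta}+Cs^{1/40}.
\]
\end{lemma}

\begin{proof}
Choose $\psi$ with $\|\psi'\|_\infty\le C/s$. The difference to be estimated equals $\sum_{n>n_1}\int\psi(\rho_n-\rho_{n/2})$. Proposition \ref{p:minor} bounds the terms with $n\le s^{-41/40}$. For the other terms, $k_n$ has zero mean, so \eqref{eq:ker} gives $\|\psi*k_n\|_\infty\le C/(ns)$. These terms add up to at most $Cs^{1/40}$.
\end{proof}

For $j\ge1$, define the compact set
\[
\mathcal D_j=\{\theta\in\TT:\|q\theta\|\ge q^{-5/4}/j\ \text{ for all }q\ge1\}.
\]
The union of the $\mathcal D_j$ has full Lebesgue measure.

\begin{proposition}[Structure of $\sigma$]\label{p:ac}
Let $f$ be a base function of scale $S$.
\begin{enumerate}
\item $\sigma$-almost every irrational belongs to some $\mathcal D_j$.
\item For each $j$ there is $n(j)$, independent of $f$ and $S$, such that for every compact $Z\subset\mathcal D_j$ and every $n_1\ge\max(S,n(j))$,
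\[
\Big|\sigma(Z)-\int_Z\rho_{n_1}\,d\theta\Big|\le C(n_1/S)^{-\delta}.
\]
\item The restriction of $\sigma$ to the irrationals is absolutely continuous.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Q$ be a large power of $2$, and put $s=Q^{-9/4}$ and $n_1=Q^2$. Let $Z_Q$ be the set of points within distance $s$ of a reduced fraction with denominator in $[Q,2Q)$. If $\theta\in Z_Q^s$ and $1\le q<Q$, then
\[
\|q\theta\|\ge\frac1{2Q}-2Qs\ge\frac1{4Q}.
\]
So $H_n(\theta)\ge\min(Q,n/(4Q))\ge n^{2/5}$ for $Q^2\le n\le Q^{5/2}$. Since $s^{-41/40}\le Q^{5/2}$, Lemma \ref{l:test} applies to $Z_Q$.

The fractions are $1/(4Q^2)$-separated, so $\psi$ has integral at most $Cs$ on each arc of length $Q^{-2}$. Therefore
\[
\Big|\int\psi\rho_{n_1}\Big|\le\|\psi*\Phi_{n_1}\|_\infty\le CQ^2s=CQ^{-1/4}.
\]
Thus $\sigma(Z_Q)$ decays like a power of $Q$. By the Borel--Cantelli lemma, $\sigma$-almost every $\theta$ satisfies $|\theta-l/q|>q^{-9/4}$ for all reduced fractions $l/q$ with $q$ large. If such a $\theta$ is irrational, it belongs to some $\mathcal D_j$.

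(2) On $\mathcal D_j$ we have $H_n\ge(n/j)^{4/9}$. If $n\le s^{-41/40}$, then $ns\le n^{1/41}$. By \eqref{eq:H}, we get $H_n\ge\frac12(n/j)^{4/9}n^{-1/41}$ on $Z^s$. Since $4/9-1/41>2/5$, we have $Z^s\subset\mathfrak m_n$ as soon as $n$ exceeds some $n(j)$. Apply Lemma \ref{l:test} and let $s\to0$.

(3) Letting $n_1\to\infty$ in (2) shows that $\sigma(Z)=0$ for every compact $Z\subset\mathcal D_j$ with $|Z|=0$. We conclude by (1) and the inner regularity of $\sigma$.
\end{proof}

\section{Keplerian shear and Lebesgue spectrum for interval exchanges}\label{s:end}

We combine the previous sections with two known results.

\begin{theorem}[Weak mixing]\label{th:wm}\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem A]{AF}} If $\pi$ is not a rotation, almost every $T_\lambda$ is weakly mixing.
\item \textup{\cite[Theorem 1.5]{AFS}} If $g\ge2$, there is $c_2>0$ with the following property. For almost every $\lambda$ there is $C(\lambda)$ such that, for every Lipschitz $f_1$ of zero mean, every $f_2\in L^2$ and every $L\ge1$,
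\[
\frac1L\sum_{k<L}\Big|\int_0^1f_1\circ T_\lambda^k\cdot f_2\Big|^2\le C(\lambda)\|f_1\|_{\mathrm{Lip}}\|f_1\|_2\|f_2\|_2^2\,L^{-c_2}.
\]
\end{enumerate}
\end{theorem}

In \cite{AFS} the hypothesis is that $\pi$ is not of rotation class, which is equivalent to $g\ge2$.

\subsection{From weak mixing to keplerian shear}

\begin{proof}[Proof of Theorem \ref{th:shear}]
Let $M\ge1$ be an integer. In the definition of $D_k$, restricting to intervals with endpoints in $\frac1M\Z$ changes the supremum by at most $C/M$. So $W_L(\lambda)\to0$ whenever $T_\lambda$ is weakly mixing. By Proposition \ref{p:transfer}, for every $\eta>0$,
\[
\EE(D_n)\le C\eta^{c_1}+\PP\big(W_{\lceil n^{1/4}\rceil}>\eta\big).
\]
Letting $n\to\infty$ and then $\eta\to0$ proves (2).

Let $g\ge2$. Approximate the indicator of each $[0,j/M)$, within $C/M$ in $L^1$, by a function with values in $[0,1]$ and Lipschitz constant at most $M$. Theorem \ref{th:wm}(2), applied to these functions minus their means, gives
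\[
W_L(\lambda)\le C/M+CM^2\big(C(\lambda)ML^{-c_2}\big)^{1/2}.
\]
Taking $M=\lceil L^{c_2/7}\rceil$, we find that $\sup_LL^{c_2/7}W_L$ is finite almost everywhere. Let $\Lambda_\varepsilon$ be a sublevel set of this function with measure greater than $1-\varepsilon$. Then Proposition \ref{p:transfer}, with $\eta$ a multiple of $L^{-c_2/7}$, gives (3).

It suffices to check (1) on a family of functions with dense span. If $\pi$ is not a rotation, take the functions $\varphi(\lambda)\one_J(x)$, with $\varphi$ bounded and $J$ an interval, and use (2). If $\pi$ is a rotation, then $T_\lambda x=x+\omega(\lambda)$ modulo $1$, with $\omega$ affine and not constant on $\Delta$. Take the functions $\varphi(\lambda)e(kx)$ and use the Riemann--Lebesgue lemma.
\end{proof}

\subsection{The spectral type and its multiplicity}

\begin{proof}[Proof of Theorem \ref{th:leb}]
\emph{Absolute continuity.} The vectors of $L^2(\mu)$ whose spectral measure is absolutely continuous on the irrationals form a closed invariant subspace. By Proposition \ref{p:ac}, it contains the base functions. It therefore contains the indicator of each level over each cylinder $\Delta_\gamma$, $\gamma\in\Gamma(S)$.

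As $S\to\infty$, these sets form finer and finer partitions of $X$, which separate the points of a set of full measure. Indeed the levels have length at most $1/S$, and the cylinders shrink to a point because the positive path $\gamma_*$ occurs infinitely often. So the subspace is all of $L^2(\mu)$.

An atom at $\theta\neq0$ would give the eigenvalue $e(\theta)$ to a set of exchanges of positive measure, contrary to Theorem \ref{th:wm}(1). An atom at $0$ comes from the invariant functions. Hence the spectrum is absolutely continuous on their orthogonal complement.

\emph{Equivalence with Lebesgue measure.} Fix a path $\gamma_0$ starting at $\pi$, and a Borel set $Z\subset\TT$ with $|Z|>0$. We find a function, supported over $\Delta_{\gamma_0}$, whose spectral measure charges $Z$. We may assume that $Z$ is a compact subset of some $\mathcal D_j$.

Let $S>|h^{\gamma_0}|$ be a large power of $2$. Let $f$ be the base function of scale $S$ with $\A_\gamma=\A$ if $\gamma$ extends $\gamma_0$, and $\A_\gamma=\emptyset$ otherwise. Since $|I^\gamma|\ge1/|h^\gamma|$, Lemma \ref{l:over} gives $\hat\sigma(0)=\|f\|_2^2\ge m_0$, for some $m_0>0$ independent of $S$.

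Let $M$ be a power of $2$ and $n_1=MS$. The visits to the support of $f$ are at least $S$ steps apart. So the nonnegative numbers $\hat\sigma(m)$ satisfy
\[
\hat\sigma(m)=0\quad\text{for }0<|m|<S,\qquad\sum_{|m|\le2n_1}\hat\sigma(m)\le4M+1.
\]
Proposition \ref{p:ac}(2) now gives
\[
\sigma(Z)\ge m_0|Z|-(4M+1)\sup_{|m|\ge S}|\widehat{\one_Z}(m)|-CM^{-\delta}.
\]
This is positive if we choose first $M$ and then $S$ large enough. As $0\notin Z$, the value $\sigma(Z)$ does not change if we subtract $\EE_\mu(f|\mathcal I)$ from $f$.

\emph{Multiplicity.} We have shown that, for every cylinder, the functions supported over it with zero mean on each fiber form an invariant subspace of Lebesgue maximal spectral type. There are infinitely many disjoint cylinders, and the corresponding subspaces are orthogonal. So the multiplicity is infinite almost everywhere. It is countable because $L^2(\mu)$ is separable.
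\end{proof}

\subsection{Prescribed times and frequencies}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $c\in(0,1)$ be as in Theorem \ref{th:shear}(3); the constant of the corollary will be smaller. It suffices to prove (1) and (2) for $\lambda$ in a fixed set $\Lambda_\varepsilon$.

(1) We follow the usual variance argument \cite{DEL}. For every interval $J$, since the $n_k$ are distinct,
\[
\int_{\Lambda_\varepsilon\times[0,1)}\Big|\frac1N\sum_{k\le N}\one_J(T_\lambda^{n_k}x)-|J|\Big|^2d\mu\le\frac1{N^2}\sum_{k,l\le N}\EE\big(\one_{\Lambda_\varepsilon}D_{|n_k-n_l|}\big)=O(N^{-c}).
\]
Let $\mathrm{disc}_N$ be the discrepancy of the first $N$ terms. We use the intervals $[0,j/M)$ with $M=\lceil N^{c/3}\rceil$. They show that the integral of $\mathrm{disc}_N^2$ is $O(M^{-2}+MN^{-c})=O(N^{-2c/3})$.

Fix an integer $p>3/c$. Along $N_i=i^p$, the series $\sum_iN_i^{c/3}\mathrm{disc}_{N_i}^2$ is integrable, so $\mathrm{disc}_{N_i}=O(N_i^{-c/6})$ almost everywhere. Between $N_i$ and $N_{i+1}$ the discrepancy varies by $O(1/i)=O(N_i^{-1/p})$. This proves (1).

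(2) The series $\sum_k\EE(\one_{\Lambda_\varepsilon}D_{n_k})$ converges. So $D_{n_k}\to0$ almost everywhere on $\Lambda_\varepsilon$, which is mixing along $(n_k)$.

(3) Let $(f_j)$ be dense among the functions of zero mean in $L^2([0,1))$. The spectral measure of $(\lambda,x)\mapsto f_j(x)$ for $T$ is the average of the spectral measures of $f_j$ for the $T_\lambda$. By Theorem \ref{th:leb} it does not charge $Z$. So, for almost every $\lambda$, the spectral measure of every $f_j$ for $T_\lambda$ vanishes on $Z$. This extends to all functions of zero mean by density.
\end{proof}

\end{document}
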